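\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Stwo}{\mathbb S^2}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Cov}{Cov}

\title{B\"acklund directions, soliton insertion, and decay of correlations for the integrable Heisenberg circuit}
\author{Claude}
\date{Autonomous unpublished manuscript}

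\begin{document}
\maketitle

\begin{abstract}
We prove that the integrable classical spin circuit of Krajnik and Prosen is mixing at a polynomial rate in its maximum entropy state. The time correlations of all local Lipschitz observables are $O(t^{-1/2}\log t)$, uniformly in space. The proof extends a random trajectory to a higher dimensional lattice by refactorizing its $2\times2$ Lax matrices. An exact formula for the insertion of a soliton shows that correlations vary slowly in the new directions, along which they can be averaged out.
\end{abstract}

\section{Introduction}
\label{sec:intro}
How an infinite deterministic system returns to equilibrium is an old question of statistical mechanics. The classical solved cases are the ideal gas \cite{VS}, hard rods \cite{AGL}, and the harmonic chain \cite{LL}. Each of them can be mapped explicitly to a free system.

A basic interacting model is the integrable classical Heisenberg chain \cite{Ishimori}. Its discrete time version is known in geometry as the doubly discrete smoke ring flow \cite{Hoffmann,PSW}. Krajnik and Prosen \cite{KP} formulated it as a circuit of two-spin gates and proposed it as a test case for the rigorous study of transport. For independent uniform spins their simulations show that the spin correlation decays like $t^{-2/3}$. We know of no published proof that correlations in this circuit decay at all, or that it is ergodic.

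Several related results are available. Angelopoulos, Killip, and Visan \cite{AKV} constructed the Gibbs dynamics of the continuous time chain. Croydon and Sasada \cite{CS} used a Burke property to prove ergodicity of discrete KdV equations, whose time step is a coordinate direction of the underlying lattice. Aggarwal \cite{Aggarwal} derived the effective velocities of quasiparticles in the Toda lattice, and Kapustin \cite{Kapustin} proved thermalization for a class of algebraic Floquet systems. Closest to our work is the recent proof of mixing for the KdV flow with white noise data \cite{KdV}, which deforms the potential at a marked eigenvalue by double commutation.

Here we show that any two local Lipschitz observables of the circuit, separated by $x$ cells and $t$ time steps, satisfy
\[
|\Cov(f,g)|\le C\,\frac{\log(2+|x|+|t|)}{\sqrt{1+|x|+|t|}} .
\]
The mechanism is familiar from the kinetic theory of integrable systems \cite{GHKV}. Each soliton that passes between two observations displaces the second one, and the number of such solitons fluctuates by $\sqrt t$. One additional soliton is therefore hard to detect. Three features of the model shape the proof:
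\begin{enumerate}
\item Spins are independent along space-like paths (Lemma~\ref{lem:random}), but time is not a direction of this kind.
\item The spectral problem is not self-adjoint. We never locate its eigenvalues. An identity for the Laplacian in the spectral parameter (Theorem~\ref{thm:insertion}) takes their place.
\item The displacement caused by a soliton is a double B\"acklund transformation, not a translation of the circuit. We treat it as a translation in a lattice whose dimension grows with $t$.
\end{enumerate}

The rest of this section recalls the Lax matrices and the circuit. Section~\ref{sec:paths} constructs the random nets, and Section~\ref{sec:BT} describes their B\"acklund transformations. The insertion formula is proved in Section~\ref{sec:insertion}, and the main result, Theorem~\ref{thm:main}, in Section~\ref{sec:decay}.

\subsection{Preliminaries and notation}
A \emph{spin} $S\in\Stwo$ is identified with the line in $\C^2$ that is the range of the projection $P_S=\frac12(1+S\cdot\sigma)$, where $\sigma$ is the vector of Pauli matrices. We put $Q_S=P_{-S}=1-P_S$. Invertible matrices act on spins through their lines.

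The inner product on $\C^2$ is antilinear in its first argument, and $u\wedge v=\det(u,v)$. For a unit vector $u$ let $u^\perp$ be the orthogonal unit vector with $u\wedge u^\perp=1$. If the unit vectors $u,v$ represent $S,S'$, then $|S-S'|=2|u\wedge v|$.

A \emph{uniform} spin is distributed according to normalized area. If $S$ is uniform and $S'$ is fixed, then $|\langle u,v\rangle|^2$ is uniform on $[0,1]$. The action of a matrix $A$ on $\Stwo$ has Jacobian
\begin{equation}\label{eq:jac}
|\det A|^2/\|Au\|^4
\end{equation}
at the spin represented by the unit vector $u$. Finally, $\|\cdot\|_p$ is the $L^p$ norm of a random variable and $r_-=\max(-r,0)$.

\subsection{Lax matrices and their refactorization}
For $z$ in the upper half plane $\HH$ let
\begin{equation}\label{eq:lax}
B_z(S)=B_z(S,\lambda)=Q_S+b_z(\lambda)P_S,\qquad b_z(\lambda)=\frac{\lambda-z}{\lambda-\bar z}.
\end{equation}
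This matrix has determinant $b_z$, equals $1$ at $\lambda=\infty$, and satisfies
\begin{equation}\label{eq:reality}
B_z(S,\lambda)B_z(S,\bar\lambda)^*=1,\qquad B_z(S)B_z(-S)=b_z .
\end{equation}
For $z\ne w$ write $\kappa=\kappa(z,w)=|b_z(w)|=|b_w(z)|\in(0,1)$. The next lemma is known \cite{Veselov,KP}. We include a proof because we need its formulas.

\begin{lemma}\label{lem:swap}
Let $z\ne w$ and $S,n\in\Stwo$. The equation
\begin{equation}\label{eq:square}
B_w(n')B_z(S)=B_z(S')B_w(n)
\end{equation}
has the unique solution $n'=B_z(S,w)n$, $S'=B_w(n,z)S$. It satisfies $S=B_w(n',z)^*S'$. Both $(S,n)\mapsto(S',n')$ and $(S,n')\mapsto(n,S')$ are volume preserving diffeomorphisms of $\Stwo\times\Stwo$.
\end{lemma}
\begin{proof}
Comparing kernels at $\lambda=w$ and $\lambda=z$ shows that $n'$ and $S'$ must be as stated. With this choice the possible poles of $B_w(n')B_z(S)B_w(n)^{-1}B_z(S')^{-1}$ at $w$ and $z$ cancel. This product has determinant $1$, so by \eqref{eq:reality} it has no poles in the lower half plane either. Hence it equals $1$.

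Let the unit vectors $s,u$ represent $S,n$. Put $B=B_w(n,z)$, $\tilde B=B_w(n',z)$, and
\[
\chi=\|Bs\|^2=\|B_z(S,w)u\|^2=1-(1-\kappa^2)|\langle s,u\rangle|^2,\qquad s'=Bs/\sqrt\chi .
\]
At $\lambda=z$, equation \eqref{eq:square} reads $\tilde BQ_S=Q_{S'}B$. Thus, in the bases $(s,s^\perp)$ and $(s',s'^\perp)$, the matrix $B$ is upper triangular, $\tilde B$ is lower triangular, and their lower right entries agree. So do their nonzero determinants. It follows that $\tilde B^*s'=\sqrt\chi\,s$.

By \eqref{eq:jac}, the three diffeomorphisms
\[
(S,n)\mapsto(S,n'),\qquad (S,n)\mapsto(S',n),\qquad (S',n')\mapsto(S,n')
\]
all have Jacobian $\kappa^2/\chi^2$ at corresponding points. Each map in the statement is composed of one of them and the inverse of another.
\end{proof}

We call $(S,n')\mapsto(n,S')$ a \emph{swap}.

\subsection{The Heisenberg circuit}
\label{sec:circuit}
Fix a real $\tau\ne0$. The gate of \cite{KP} sends $(S_1,S_2)$ to
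\[
S_1'=\frac{\varsigma S_1+\tau^2S_2+\tau S_1\times S_2}{\varsigma+\tau^2},\qquad S_2'=S_1+S_2-S_1',\qquad \varsigma=\frac{1+S_1\cdot S_2}2 .
\]
The Lax relation of \cite[Section 2.4]{KP} says that the gate is a swap:
\begin{equation}\label{eq:gate}
B_{z_2}(S_2)B_{z_1}(S_1)=B_{z_1}(S_2')B_{z_2}(S_1'),\qquad z_1=\tau+\tfrac i2,\quad z_2=\tfrac i2 .
\end{equation}

\begin{definition}
The \emph{Heisenberg circuit} is the map $T$ of $(\Stwo)^\Z$ that applies the gate to all pairs $(2j,2j+1)$ and then to all pairs $(2j-1,2j)$. We write $U$ for the shift by two sites and $\Prob$ for the product of uniform measures.
\end{definition}

Both $T$ and $U$ preserve $\Prob$. Fix $L\ge1$. An \emph{observable} is a real Lipschitz function $f$ of $S_0,\dots,S_{2L-1}$, and $\|f\|_{\rm Lip}$ is the sum of its supremum norm and its Lipschitz constant. From now on $C,c>0$ denote constants that depend only on $\tau$ and $L$.

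\section{Random nets}
\label{sec:nets}
Two constants attached to a single edge will appear throughout, so we compute them first.

\begin{example}[One edge]
Let $S$ be uniform and let $u$ be a fixed unit vector. Then $\chi=\|B_z(S,w)u\|^2$ is uniform on $[\kappa^2,1]$. In particular $\E\log^2\chi\le2$ and $\E[\kappa^2/\chi^2]=1$. By Jensen's inequality,
\begin{equation}\label{eq:gamma}
\theta:=\E\,\frac\kappa\chi<1,\qquad
\gamma(w,z):=\E\log\frac\chi\kappa=\frac{1+\kappa^2}{1-\kappa^2}\log\frac1\kappa-1>0 .
\end{equation}
Moreover $\log(1/\kappa)-1\le\gamma(w,z)\le\log(1/\kappa)$, so $\gamma(w,z)\to\infty$ as $w\to z$.
\end{example}

Accordingly we can fix a closed disc $\Lambda\subset\HH\setminus\{z_1,z_2\}$, close to $z_1$, on which
\begin{equation}\label{eq:Lambda}
\gamma(w,z_1)\ge2\gamma(w,z_2).
\end{equation}

\subsection{Independence along increasing paths}
\label{sec:paths}
For a finite set $Z\subset\HH$ consider the lattice $\Z^Z$ with basis $(e_z)_{z\in Z}$. We abbreviate $e_{z_1},e_{z_2}$ to $e_1,e_2$ and write $|y|$ for the $\ell^1$ norm.

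\begin{definition}
A \emph{net} $\omega$ assigns a spin $S_z(y)$ to each edge $(y,y+e_z)$ in such a way that
\[
B_w(S_w(y+e_z))\,B_z(S_z(y))=B_z(S_z(y+e_w))\,B_w(S_w(y))
\]
on every square. A path is \emph{increasing} if all its steps are basis vectors.
\end{definition}

Consider a box with lowest corner $q$ and highest corner $q'$. The product $\Phi(\lambda)$ of the Lax matrices along an increasing path from $q$ to $q'$, with the first edge on the right, does not depend on the path. The spins on one such path determine the net on the box through swaps. The next lemma combines multidimensional consistency \cite{BS} with the Burke property \cite{CS}.

\begin{lemma}\label{lem:random}
There is a random net on $\Z^Z$, unique in law, whose spins along every increasing path are independent and uniform. Its law is translation invariant. For $Z'\subset Z$ its restriction to $\Z^{Z'}$ is the random net on $\Z^{Z'}$.
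\end{lemma}
\begin{proof}
Put independent uniform spins on one increasing path from $q$ to $q'$. Swaps produce a factorization of $\Phi$ along any other such path, again with independent uniform spins.

Almost surely $\Phi(z)\ne0$ for all $z\in Z$. On this event the factorization along a given path is unique. Indeed, if the first edge has parameter $z$, then its spin is the kernel of $\Phi(z)$, and the remaining product again vanishes nowhere on $Z$. Two paths through a common edge are related by swaps that do not involve this edge, so they give it the same spin.

This defines a random net on the box, and its law is the only possible one. Increasing paths in a smaller box extend to increasing paths in a larger one. The laws are therefore consistent, and Kolmogorov's extension theorem completes the proof.
\end{proof}

Place the spins $S_j$ of the circuit on the staircase that passes through $0$ with steps $e_1,e_2,e_1,\dots$. By \eqref{eq:gate}, the trajectory under $\Prob$ is the random net on $\Z^{\{z_1,z_2\}}$. The map $T$ is the translation by $e_2-e_1$, and $U$ is the translation by $e_1+e_2$.

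From now on $z_1,z_2\in Z$. The \emph{window} at $y\in\Z^Z$ consists of the first $2L$ edges of the staircase starting at $y$, and $f_y$ denotes the observable $f$ evaluated on this window.

\begin{lemma}\label{lem:sums}
Let $y_0,\dots,y_k$ be the vertices of an increasing path whose steps have parameters in $\Lambda$. If $\|g\|_{\rm Lip}\le1$ and $\E g=0$, then for all real $\beta_j$
\[
\Big\|\sum_j\beta_j\,g_{y_j}\Big\|_4\le C\sqrt{k+1}\,\max_j|\beta_j| .
\]
\end{lemma}
\begin{proof}
We first show that a window forgets its initial spins. Suppose an increasing path consists of $\ell\le2L$ edges with parameters in $\{z_1,z_2\}$, followed by $k$ edges with parameters $w_i\in\Lambda$ and spins $m=(m_1,\dots,m_k)$. Let $S'$ be the spins on the translates of the first $\ell$ edges by $\sum e_{w_i}$. We claim that there is a map $\Xi$ with Lipschitz constant at most $C^{k+1}$ such that
\begin{equation}\label{eq:forget}
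\E|S'-\Xi(m)|\le Ce^{-ck}.
\end{equation}

We use induction on $\ell$, the case $\ell=0$ being empty. Swap the last of the $\ell$ edges, of parameter $z$, through the $k$ edges that follow it. By Lemma~\ref{lem:swap} its spin evolves by
\[
V_i=\big(B_{w_i}(m_i,z)^*\big)^{-1}V_{i-1},
\]
and $m_i$ is replaced by a smooth function $m_i'$ of $(V_{i-1},m_i)$. Define $\tilde V_i$ and $\tilde m_i'$ in the same way with $V_0$ replaced by a fixed spin. These are functions of $m$ with Lipschitz constant at most $C^{k+1}$.

One step multiplies $|V-\tilde V|$ by $\kappa/\sqrt{\chi\tilde\chi}$. Given the earlier steps, $\chi$ and $\tilde\chi$ are each uniform on $[\kappa^2,1]$. By Cauchy--Schwarz and \eqref{eq:gamma}, the conditional mean of this factor is at most a constant $\theta_0<1$, uniformly on $\Lambda$. Hence $\E|V_i-\tilde V_i|$ and $\E|m_i'-\tilde m_i'|$ are at most $C\theta_0^{\,i}$.

Apply the induction hypothesis to the other $\ell-1$ edges and the last $j=\lfloor\eta k\rfloor$ of the spins $m'_i$. Its error is $Ce^{-cj}$, and replacing these $m_i'$ by $\tilde m_i'$ adds at most $C^{j+1}\theta_0^{\,k-j}$. A small constant $\eta>0$ gives \eqref{eq:forget}.

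Now let $m_1,\dots,m_k$ be the spins on the given path, translated so that it starts at the end of the window at $y_0$. Let $\cF_j$ be generated by that window and $m_1,\dots,m_j$, and let $\cF_{-1}$ be trivial. Then $g_{y_j}$ is $\cF_j$-measurable. By \eqref{eq:forget} it is within $Ce^{-cl}$ in $L^1$ of a function of $m_{j-l+1},\dots,m_j$, and this function is independent of $\cF_{j-l}$. Since $|g|\le1$, the variables
\[
d_{j,l}=\E[g_{y_j}\mid\cF_{j-l}]-\E[g_{y_j}\mid\cF_{j-l-1}],\qquad 0\le l\le j,
\]
satisfy $\|d_{j,l}\|_4\le Ce^{-cl/4}$. Their sum over $l$ is $g_{y_j}$. For fixed $l$ they are martingale differences, so Burkholder's inequality \cite{Burkholder} gives
\[
\Big\|\sum_j\beta_jd_{j,l}\Big\|_4\le C\Big(\sum_j\beta_j^2\|d_{j,l}\|_4^2\Big)^{1/2}.
\]
Summing over $l$ proves the lemma.
\end{proof}

\subsection{B\"acklund transformations and Weyl lines}
\label{sec:BT}
Let $\omega$ be a net and $w\in\HH\setminus Z$. A \emph{solution} at $w$ is a field of nonzero vectors with
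\[
\psi(y+e_z)=B_z(S_z(y),w)\,\psi(y).
\]
It is determined by its value at one vertex. We use the same word for the field $n(y)$ of spins that it represents.

\begin{definition}
The \emph{B\"acklund transform} $D(\omega,n)$ of $\omega$ by a solution $n$ at $w$ has the spins $B_w(n(y),z)S_z(y)$.
\end{definition}

By \eqref{eq:square} this is the gauge transformation by $B_w(n(y))$. Hence $\hat\omega=D(\omega,n)$ is a net, and on a box
\begin{equation}\label{eq:gauge}
\hat\Phi=B_w(n(q'))\,\Phi\,B_w(n(q))^{-1}.
\end{equation}
The range of $B_w(n,w)$ is the line $-n$, so $-n$ is a solution for $\hat\omega$. By \eqref{eq:reality} we have $D(\hat\omega,-n)=\omega$.

Suppose that $\omega$ is the random net on a box and that $n(q)$ is uniform and independent of it. Applying the first map of Lemma~\ref{lem:swap} along a path from $q$ to $q'$ shows that
\begin{equation}\label{eq:burke}
(\hat\omega,n(q'))\quad\text{has the same law as}\quad(\omega,n(q)).
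\end{equation}

Two particular solutions come from one more lattice direction. Regard the random net $\omega$ as a layer of the random net on $\Z^{Z\cup\{w\}}$, and define the \emph{Weyl lines}
\[
n^+(y)=S_w(y),\qquad n^-(y)=-S_w(y-e_w).
\]
Both are solutions at $w$, and $D(\omega,n^\pm)$ is the layer translated by $\pm e_w$. At each vertex they are independent and uniform, since the two edges form an increasing path. Choose vector solutions $\psi^\pm$ for them that have norm one at $q$, and put
\[
R(y)=\log\frac{\|\psi^-(y)\|}{\|\psi^+(y)\|},\qquad \gamma_w(y)=\sum_{z\in Z}y_z\,\gamma(w,z).
\]

\begin{lemma}\label{lem:R}
For all vertices $y,y'$ the increment $R(y')-R(y)$ has mean $\gamma_w(y'-y)$ and variance at most $C|y'-y|$. The constant does not depend on $w$ or $Z$.
\end{lemma}
\begin{proof}
It suffices to treat the ends of an increasing path, since $y$ and $y'$ are both reached by increasing paths from their coordinatewise minimum.

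The line $n^-$ at the start of the path is independent of the spins on it. So $\|\psi^-\|$ changes by independent factors $\sqrt\chi$, with $\chi$ uniform on $[\kappa^2,1]$. The line $n^+$ at the end of the path is also independent of these spins. Going backwards, $\|\psi^+\|$ therefore changes by independent factors distributed like $\sqrt\chi/\kappa$. The claim follows from \eqref{eq:gamma} and $\E\log^2\chi\le2$.
\end{proof}

\subsection{Inserting a soliton}
\label{sec:insertion}
Fix a box from $q$ to $q'$. Let $\xi$ be a unit vector representing a uniform spin that is independent of the net. Almost surely the holomorphic vector $\Phi(\lambda)\xi$ has no zero in $\HH$. Its logarithmic norm is then smooth and subharmonic, with
\begin{equation}\label{eq:laplace}
\Delta\log\|\Phi\xi\|=2\,\frac{|\Phi\xi\wedge\Phi'\xi|^2}{\|\Phi\xi\|^4}.
\end{equation}

For $w\notin Z$ the solutions $n$ at $w$ form a projective line. On this line define the function $h$ and the measure $\mu_\omega$ by
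\[
h=\log\frac{\|\psi(q')\|^2}{\|\psi(q)\|^2},\qquad d\mu_\omega=\frac1\pi\,|\partial_\zeta h|^2\,d^2\zeta .
\]
Here $\psi$ is a vector solution representing $n$, and $\zeta$ is any holomorphic coordinate. The measure does not depend on the choice of $\zeta$. The following identity plays the role of Mecke's formula \cite{Mecke} for adding a point to a Poisson process.

\begin{theorem}\label{thm:insertion}
For every bounded measurable function $F$ of the net on the box and every $w\in\HH\setminus Z$,
\[
\E\Big[F(\omega)\,\Delta\log\|\Phi\xi\|\big|_{\lambda=w}\Big]
=\frac1{2(\im w)^2}\,\E\int F\big(D(\omega,n)\big)\,d\mu_\omega(n).
\]
\end{theorem}
\begin{proof}
Let $m$ be the solution at $w$ for which $\xi$ represents $m(q)$, and put $\hat\omega=D(\omega,m)$ and $n=-m$. Then $\omega=D(\hat\omega,n)$. By \eqref{eq:burke}, $\hat\omega$ is the random net, and $n(q')$ is uniform and independent of it.

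We express the weight in these variables. Equations \eqref{eq:reality} and \eqref{eq:gauge} give
\[
\Phi(\lambda)\xi=\big(Q_{n(q')}+b_w(\lambda)P_{n(q')}\big)\,\hat\Phi(\lambda)\xi .
\]
Write $\xi=v^\perp$ and $A=\hat\Phi(w)$. Then $v$ represents $n(q)$ and $Av$ represents $n(q')$. At $\lambda=w$ the vector $\Phi\xi$ is orthogonal to $Av$ and has norm $|\det A|/\|Av\|$. The component of $\Phi'\xi$ along $Av$ has norm $|b_w'(w)|\,|\langle Av,Av^\perp\rangle|/\|Av\|$. Since $|b_w'(w)|=1/(2\im w)$, the quantity \eqref{eq:laplace} equals
\[
\frac1{2(\im w)^2}\,\frac{|\langle Av,Av^\perp\rangle|^2}{|\det A|^2}.
\]

By \eqref{eq:jac}, the uniform measure for $n(q')$ is $|\det A|^2\|Av\|^{-4}$ times the uniform measure for $n(q)$. In the coordinate $\psi(q)=v+\zeta v^\perp$, the latter is $d^2\zeta/\pi$ at $\zeta=0$. At the same point $\partial_\zeta h=\langle Av,Av^\perp\rangle/\|Av\|^2$, where $h$ is computed for $\hat\omega$. The weighted measure is therefore $\mu_{\hat\omega}/(2(\im w)^2)$.
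\end{proof}

A solution between the two Weyl lines follows $n^+$ where $R$ is small and $n^-$ where $R$ is large. Its B\"acklund transform contains a soliton at the transition. Under $\mu_\omega$ the position of this soliton, measured by $R$, is almost uniform. Here is the precise statement, in which $f^\pm_x=f_{x\pm e_w}$.

\begin{lemma}\label{lem:position}
Let $w\in\Lambda\setminus Z$ and $\|f\|_{\rm Lip},\|g\|_{\rm Lip}\le1$, and suppose that the box contains the windows at $x$ and $y$. Put
\[
r_1=R(x),\qquad r_2=R(y)-R(x),\qquad r_3=R(q')-R(y).
\]
Then
\[
(\im w)^2\,\E\Big[f_xg_y\,\Delta\log\|\Phi\xi\|\big|_{\lambda=w}\Big]
=\E\big[r_1f_x^-g_y^-+r_2f_x^+g_y^-+r_3f_x^+g_y^+\big]
\]
up to an error of at most $C\big(1+\sum_i\E(r_i)_-\big)$.
\end{lemma}
\begin{proof}
Use the coordinate $\psi=\psi^-+\zeta\psi^+$ and put $s=\log|\zeta|$. At a vertex $v$, the vector $\psi(v)$ is proportional to $u^-+\zeta_vu^+$. Here $u^\pm$ are unit vectors representing $n^\pm(v)$, and $\zeta_v$ is a constant multiple of $\zeta$ with $|\zeta_v|=e^{s-R(v)}$. We have
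\[
\zeta\,\partial_\zeta h=k_{q'}-k_q,\qquad
k_v=\frac{\langle u^-+\zeta_vu^+,\zeta_vu^+\rangle}{\|u^-+\zeta_vu^+\|^2}.
\]

Let $\epsilon_v=k_v-\mathbf 1_{\{s>R(v)\}}$ and $\delta_v=|u^-\wedge u^+|$. Outside the annulus $\frac12\le|\zeta_v|\le2$ we have $|\epsilon_v|\le2e^{-|s-R(v)|}$. Inside it,
\[
|k_v|^2\le\frac4{\delta_v^2+|\zeta_v+\langle u^+,u^-\rangle|^2}.
\]
Consequently
\[
\int\big(|\epsilon_v|+|\epsilon_v|^2\big)\frac{d^2\zeta}{|\zeta|^2}\le C\log\frac2{\delta_v}.
\]
The right side has bounded expectation, because $\delta_v^2$ is uniform on $[0,1]$. Let $I$ be the interval between $R(q)=0$ and $R(q')$. We conclude that $\mu_\omega$ differs from $\mathbf 1_I(s)\,d^2\zeta/(\pi|\zeta|^2)$ by a measure of expected total variation at most $C$. The latter measure projects to $2\,ds$ on $I$.

Next, $f_x(D(\omega,n))$ is a Lipschitz function of $n(x)$. Its Lipschitz constant is at most $C$, since the window contains only edges with parameters $z_1,z_2$. It therefore differs from $f_x^{\operatorname{sign}(s-R(x))}$ by at most $Ce^{-|s-R(x)|}$. The same holds for $g_y$. By Theorem~\ref{thm:insertion}, the left side in the statement equals
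\[
\E\int_I f_x^{\operatorname{sign}(s-R(x))}\,g_y^{\operatorname{sign}(s-R(y))}\,ds+O(1).
\]
For fixed values of $f_x^\pm$ and $g_y^\pm$, this integral is a Lipschitz function of $(r_1,r_2,r_3)$. It agrees with the linear expression in the statement when all $r_i\ge0$, which gives the error bound.
\end{proof}

\begin{remark}
Taking $f=g=1$ and letting the box grow in the direction $e_z$ yields $(\im w)^2\Delta_w\gamma=2\gamma$. This agrees with \eqref{eq:gamma}, which is the Legendre function $Q_1$ of the hyperbolic cosine of the hyperbolic distance from $w$ to $z$.
\end{remark}

\subsection{Decay of correlations}
\label{sec:decay}
Let $f,g$ have mean zero and $\|f\|_{\rm Lip},\|g\|_{\rm Lip}\le1$. Put $\Gamma(y)=\E[f_0\,g_y]$. By Lemma~\ref{lem:random}, this is defined for every finite integer combination $y$ of the vectors $e_z$. It is an integral over finitely many spins and is continuous in the parameters as long as they stay distinct.

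Fix $p=Ne_1+N'e_2$ with $N\ge1$ and $|N'|\le N$. Fix also a smooth function $\varphi\ge0$, not identically zero, supported in $\Lambda$, and put
\[
d\nu(w)=\varphi(w)\,(\im w)^{-2}\,d^2w .
\]
By \eqref{eq:Lambda} we have $\gamma_w(p)\ge cN$ on $\Lambda$. Let $w_1,w_2,\dots$ be independent with law proportional to $\gamma_w(p)\,d\nu(w)$, and let
\[
Y_k=2(e_{w_1}+\dots+e_{w_k}).
\]
Define a linear functional $\cL$ on polynomials in an indeterminate $\Theta$ by letting $\cL(\Theta^k)$ be the average of $\Gamma(p-Y_k)$ over the $w_i$. In particular $\cL(1)=\Gamma(p)$.

\begin{proposition}\label{prop:gradient}
Let $K$ be an integer with $1\le K\le\sqrt N$. Let $\alpha,\beta$ be real polynomials of degree less than $2K$ whose coefficients have modulus at most $1$. Then
\[
|\cL(\alpha\beta)|\le CK,\qquad |\cL((1-\Theta)\alpha\beta)|\le CKN^{-1/2}.
\]
\end{proposition}
\begin{proof}
Let $Y'$ be an independent copy of the walk $Y$. Fix the first $2K$ parameters of both walks, which are almost surely distinct. Let $Z$ consist of these together with $z_1,z_2$. Put
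\[
x_i=Y'_i,\qquad y_j=p-Y_j,\qquad F=\sum_i\alpha_if_{x_i},\qquad G=\sum_j\beta_jg_{y_j}.
\]
Then $\cL(\alpha\beta)$ is the average of $\E[FG]$ over the parameters. Lemma~\ref{lem:sums} gives
\begin{equation}\label{eq:FG}
\|F\|_4+\|G\|_4\le C\sqrt K,
\end{equation}
and the first bound follows.

For the second bound choose a box with $|q'-q|\le CN$ that contains the windows at all $x_i$ and $y_j$, with a margin of $N$ steps on both sides in the direction $e_1$. Define
\[
X=\int\varphi\;\Delta\log\|\Phi\xi\|\,d^2w=\int\Delta\varphi\;\log\|\Phi(w)\xi\|\,d^2w .
\]
For each $w\notin Z$, $\log\|\Phi(w)\xi\|$ is a sum of $|q'-q|$ independent terms $\frac12\log\chi$. Minkowski's inequality gives
\begin{equation}\label{eq:X}
\|X-\E X\|_2\le C\sqrt N .
\end{equation}

We apply Lemma~\ref{lem:position} to each pair $(x_i,y_j)$ and integrate against $\nu$. To control the error put $W(w)=\gamma_w(Y_{2K}+Y'_{2K})$. Since $\gamma\le\log(1/\kappa)$, we have
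\begin{equation}\label{eq:W}
\|W\|_{L^2(\nu)}\le CK .
\end{equation}
By Lemma~\ref{lem:R} and the choice of the box, each of $r=r_1,r_2,r_3$ has mean at least $cN-W(w)$ and variance at most $CN$. Hence
\[
\E\,r_-\le\frac{\E\,(|r-\E r|+W)^2}{4cN}\le C\Big(1+\frac{W^2}N\Big).
\]
Because $K^2\le N$, the integrated error is $O(1)$ for each pair. For constant observables the same argument gives
\begin{equation}\label{eq:EX}
\E X=\int\gamma_w(q'-q)\,d\nu+O(1).
\end{equation}

Write $F^\pm,G^\pm$ for the translates of $F,G$ by $\pm e_w$. Summing over all pairs, we obtain
\begin{multline}\label{eq:sum}
\E[XFG]=\int\E\Big[G^-\sum_i\alpha_iR(x_i)(f_{x_i}^--f_{x_i}^+)\\
+F^+\sum_j\beta_jR(y_j)(g_{y_j}^--g_{y_j}^+)+R(q')F^+G^+\Big]d\nu+O(K^2).
\end{multline}

We first replace $R(x_i)$ by $R(0)$ and $R(y_j)$ by $R(p)$. By Lemma~\ref{lem:R}, the difference $R(x_i)-R(0)$ is the sum of a deterministic number of modulus at most $W$ and a centered variable of $L^2$ norm at most $C\sqrt K$. Apply Lemma~\ref{lem:sums} to the deterministic parts and the triangle inequality to the centered parts. This gives
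\[
\Big\|\sum_i\alpha_i\big(R(x_i)-R(0)\big)(f_{x_i}^--f_{x_i}^+)\Big\|_2\le C\big(W\sqrt K+K^{3/2}\big).
\]
The sum over $j$ is treated in the same way. By \eqref{eq:FG} and \eqref{eq:W}, the replacement changes \eqref{eq:sum} by $O(K^2)$.

Next we replace $X$, $R(0)$, $R(p)$, and $R(q')$ by their means. By \eqref{eq:X}, Lemma~\ref{lem:R}, \eqref{eq:FG}, and H\"older's inequality, this costs $O(K\sqrt N)$. Translation invariance gives $\E[F^-G^-]=\E[F^+G^+]=\E[FG]$. So \eqref{eq:sum} becomes
\[
\E X\,\E[FG]=\int\Big(\gamma_w(p)\big(\E[F^+G^-]-\E[FG]\big)+\gamma_w(q'-q)\,\E[FG]\Big)d\nu+O(K\sqrt N).
\]
Using \eqref{eq:EX} and $|\E[FG]|\le CK$, we arrive at
\[
\int\gamma_w(p)\big(\E[F^+G^-]-\E[FG]\big)\,d\nu=O(K\sqrt N).
\]

Divide by $\int\gamma_w(p)\,d\nu\ge cN$. Then $w$ has the law of one more step of the walk, and
\[
\E[F^+G^-]=\sum_{i,j}\alpha_i\beta_j\,\Gamma(p-Y_j-Y_i'-2e_w).
\]
Averaging over the parameters turns the left side into $\cL((\Theta-1)\alpha\beta)$.
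\end{proof}

\begin{theorem}\label{thm:main}
Let $\tau\ne0$ and $L\ge1$. There is a constant $C=C(\tau,L)$ such that, for all Lipschitz functions $f,g$ of $S_0,\dots,S_{2L-1}$ and all $x,t\in\Z$,
\[
\big|\Cov_\Prob\big(f,\;g\circ U^xT^t\big)\big|
\le C\,\|f\|_{\rm Lip}\|g\|_{\rm Lip}\,\frac{\log(2+|x|+|t|)}{\sqrt{1+|x|+|t|}} .
\]
\end{theorem}
\begin{proof}
Center and normalize $f$ and $g$. The covariance is $\Gamma(p)$ for $p=(x-t)e_1+(x+t)e_2$. The larger coordinate of $p$ has modulus $N=|x|+|t|$, and we may assume $N\ge1$.

The arguments above apply equally with the roles of $z_1$ and $z_2$ exchanged and $\Lambda$ chosen near $z_2$. Exchanging $f$ and $g$ replaces $p$ by $-p$. So we may assume that $p=Ne_1+N'e_2$ with $|N'|\le N$.

Let $a_K=K^{-1}(1+\Theta+\dots+\Theta^{K-1})$. Then $a_1=1$ and $a_K-a_{2K}=\frac12(1-\Theta)Ka_K^2$, so
\[
a_K^2-a_{2K}^2=\frac1K\,(1-\Theta)\cdot Ka_K^2\cdot\frac K2(a_K+a_{2K}).
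\]
The last two factors have degree less than $2K$ and coefficients in $[0,1]$. For $K\le\sqrt N$, Proposition~\ref{prop:gradient} therefore gives
\[
|\cL(a_K^2-a_{2K}^2)|\le CN^{-1/2},\qquad |\cL(a_K^2)|\le C/K .
\]
Let $K_0$ be the largest power of two not exceeding $\sqrt N$. Summing over $K=1,2,4,\dots,K_0/2$ yields
\[
|\Gamma(p)|=|\cL(a_1^2)|\le CN^{-1/2}\log_2K_0+C/K_0 .\qedhere
\]
\end{proof}

\begin{corollary}
The Heisenberg circuit is mixing with respect to $\Prob$, and in particular ergodic. If the initial state is absolutely continuous with respect to $\Prob$, then the expectation of every bounded measurable function converges to its equilibrium value. The convergence is $O(t^{-1/2}\log t)$ when the function and the initial density are local and Lipschitz.
\end{corollary}
\begin{proof}
The last statement is Theorem~\ref{thm:main}, after a translation and an increase of $L$. The others follow because local Lipschitz functions are dense in $L^1(\Prob)$ and $L^2(\Prob)$.
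\end{proof}

\begin{remark}
For the spins themselves the theorem gives
\[
\sup_j\big|\E[S_0(0)\cdot S_j(t)]\big|=O(t^{-1/2}\log t).
\]
Up to the logarithm, this is the rate of normal diffusion. The simulations in \cite{KP} indicate the faster rate $t^{-2/3}$, and we do not claim that our exponent is optimal. The proof concerns the state without magnetic field, and its constants are not uniform in the continuous time limit $\tau\to0$.
\end{remark}

\end{document}
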